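# Dimension-free and optimal constants in the quantitative Cheeger and isoperimetric inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Julin and Saracco proved that the relative Cheeger deficit of a set in $\mathbb R^n$ is at least $c(n)$ times its Riesz asymmetry, with an unspecified constant $c(n)>0$. We show that the constant can be taken independent of $n$, and that its best value is exactly $1$ for all large $n$. This follows from two results on the isoperimetric deficit $\delta$. In every dimension, the Fraenkel asymmetry satisfies $\alpha^2\le Cn\delta$ with $C$ universal, which is the optimal order in $n$. For all large $n$, the best constant in the Fusco–Julin inequality $\delta\ge c\beta^2$ is $2-2^{1-1/n}$.

## 1. Introduction

Let $n\ge2$ and let $B\subset\mathbb R^n$ be the unit ball. For $|E|=|B|$ define

$$\delta(E)=\frac{P(E)}{P(B)}-1,\qquad \alpha(E)=\min_y\frac{|E\Delta(B+y)|}{|B|},$$

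$$\zeta(E)=\frac1{P(B)}\Big(\int_B\frac{dx}{|x|}-\max_y\int_E\frac{dx}{|x-y|}\Big),$$

$$\beta^2(E)=\min_y\frac1{2P(B)}\int_{\partial^*E}\Big|\nu_E-\frac{x-y}{|x-y|}\Big|^2d\mathcal H^{n-1}=\delta(E)+(n-1)\zeta(E).$$

We also use the index

$$\mathcal A(E)=\min_y\frac1{|B|}\int_{E\Delta(B+y)}\min\big\{1,\ n\big||x-y|-1\big|\big\}\,dx .$$

All these quantities are extended to other volumes by scale invariance. For $0<s\le1$ the shell $\{n||x|-1|<s\}$ has volume at most $3s|B|$, so $\alpha\le3s+\mathcal A/s$. Taking $s=\alpha/6$ gives

$$\alpha^2\le12\mathcal A.\tag{1.1}$$

The Cheeger constant of $\Omega$ is $h(\Omega)=\inf\{P(E)/|E|:E\subset\Omega,\ |E|>0\}$. We write $B_\Omega$ for a ball with the volume of $\Omega$.

### Previous results

The inequality $\delta\ge c(n)\alpha^2$ is due to Fusco, Maggi and Pratelli [FuMP]. Figalli, Maggi and Pratelli [FMP2] proved it with $c(n)$ of order $n^{-17}$. This is the best dependence I know of for general sets; better powers are known for convex sets, see [KM]. Fusco and Julin [FJ] proved the stronger inequality $\delta\ge c(n)\beta^2$, or equivalently $\delta\ge c(n)\zeta$, by a compactness argument.

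For the Cheeger constant, the bound $h(\Omega)/h(B_\Omega)-1\ge c(n)\alpha^2(\Omega)$ is in [FMP1]. Julin and Saracco [JS, Theorem 2.1] used [FJ] to strengthen it to

$$\frac{h(\Omega)-h(B_\Omega)}{h(B_\Omega)}\ge c(n)\,\zeta(\Omega).\tag{1.2}$$

Recently Hensel and Laux [HL] reproved the Fusco–Julin inequality by calibration. They obtain a sharp constant for their excess in a dimension-dependent neighbourhood of the ball, and their global result uses compactness. Guerra, Machado and Ramos [GMR] showed that this neighbourhood is computable.

Optimal dimensional dependence is known for the stability of the Sobolev inequality [DEFFL]; see also [ZZ]. To my knowledge it was not known for any of the global inequalities above.

### New results

There are universal constants $c>0$ and $n_0$ for which the following two theorems hold.

**Theorem 1.** Let $\Omega\subset\mathbb R^n$ be open, with $0<|\Omega|<\infty$.

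(a) For every $n\ge2$,
$$\frac{h(\Omega)-h(B_\Omega)}{h(B_\Omega)}\ge c\Big(\zeta(\Omega)+\frac{\mathcal A(\Omega)}n\Big).$$

(b) For $n\ge n_0$,
$$\frac{h(\Omega)-h(B_\Omega)}{h(B_\Omega)}\ge\zeta(\Omega).$$
In no dimension does (1.2) hold with a constant larger than $1$.

(c) If $n\ge n_0$ and $(n-1)\zeta(\Omega)\le1-2^{1/n-1}$, then
$$\frac{h(\Omega)}{h(B_\Omega)}\ge\big(1-(n-1)\zeta(\Omega)\big)^{-1/(n-1)}.$$
This bound is sharp throughout the stated range.

**Theorem 2.** Let $E\subset\mathbb R^n$ have finite perimeter and $0<|E|<\infty$.

(a) For every $n\ge2$ we have $\delta(E)\ge c\,(\zeta(E)+\mathcal A(E)/n)$. In particular $\alpha^2(E)+\beta^2(E)\le Cn\,\delta(E)$ with $C$ universal.

(b) For $n\ge n_0$,
$$\delta(E)\ge c_n^*\,\zeta(E),\qquad c_n^*=(n-1)\frac{2^{1/n}-1}{1-2^{1/n-1}}.$$
Equivalently, $\delta(E)\ge(2-2^{1-1/n})\beta^2(E)$. These constants are optimal.

In both parts (a), the order in $n$ of each term is optimal. I do not compute $c$ or $n_0$, and I do not determine the exact constants for $n<n_0$.

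### Method

The main new tool is a radial map that collapses a sphere to a point without increasing the tilt excess (Lemma 3). It lets us cut a set without paying for the area of the cut, which would lose a factor $n$.

The other ingredients adapt known ideas. Section 3 uses the excess identity of [FJ], Fuglede's spectral gap [Fug], and a height function obtained by integrating along rays, as in [HL]. The passage from local to global by a continuous rearrangement follows [DEFFL] and goes back to Christ. Section 5 combines the Heintze–Karcher comparison with the Stam–Blachman argument; related formulas for the log-Sobolev deficit appear in [LNP, ELS]. Section 6 is a concentration-compactness argument in the spirit of Lions, with the dimension tending to infinity.

## 2. Collapsing a sphere

Put $N=n-1$, $r=|x|$, $\theta=x/r$, and

$$\tau=N\log r,\qquad\kappa=N(1-1/r)\le\tau .$$

Let $\sigma$ be the uniform probability measure on $\mathbb S=\partial B$. We normalize volume and area by

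$$dv=dx/|B|,\qquad\mathcal H=\mathcal H^{n-1}/|B|,\qquad p(E)=P(E)/|B|.$$

The *tilt measure* of $E$ is $dT_E=(1-\nu_E\cdot\theta)\,d\mathcal H$ on $\partial^*E$, where $\nu_E$ is the outer normal. Since $\operatorname{div}\theta=N/r$ and $\kappa+1=n-N/r$,

$$\mathcal F(E):=p(E)-nv(E)=T_E(\mathbb R^n)-\int_E(\kappa+1)\,dv.\tag{2.1}$$

The isoperimetric inequality $p\ge nv^{N/n}$ gives

$$\mathcal F(E)\ge v(E)\log\frac1{v(E)}.\tag{2.2}$$

Set $\mu(E)=\frac Nn\max_y\int_E|x-y|^{-1}dv$. By rearrangement, $\mu(E)\le v(E)^{N/n}$. If $v(E)=1$, comparison with $B$ gives

$$\mathcal F(E)=n\delta(E)=T_E(\mathbb R^n)-\int_{E\Delta B}|\kappa|\,dv,\qquad N\zeta(E)=1-\mu(E)\le\frac1n\int_{E\Delta B}|\kappa|\,dv.\tag{2.3}$$

The functionals $\alpha,\mathcal A,\mu$ are continuous in $L^1$. By approximation [M, Chapter 13], it therefore suffices to prove Theorem 2 and Proposition 4 for bounded smooth open sets.

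Given $R>0$, put $t=N\log(r/R)$ and

$$b=(1-e^{-t/2})^2,\qquad g=|1-e^{-t}|,\qquad j=bg,\qquad\lambda=b^{2/N},\qquad\Psi(x)=\lambda x.$$

Note that $b\le g$. Where $b\le1$, we have

$$b^2\le\lambda\le1,\qquad n(1-\lambda)\le4\log(1/b).\tag{2.4}$$

For $t>0$, using $b\log(1/b)\le1-b$, we also have

$$0\le1-j\le3e^{-t/2},\qquad nj(1-\lambda)\le8e^{-t/2}.\tag{2.5}$$

**Lemma 3.** Let $E$ be a bounded set of finite perimeter. Suppose that either

- $U=\{r>R\}$ and $A=E\cap U$, or
- $U=\{\rho<r<R\}$, with $0<\rho<R$, and $A=U\setminus E$.

Then $\Psi(A)$ has finite perimeter, $v(\Psi(A))=\int_A\lambda j\,dv$, and

$$\mathcal F(\Psi(A))\le\int_Ug^2\,dT_E-\int_Aj\big(\kappa+1-n(1-\lambda)\big)\,dv.$$

*Proof.* In the variable $w=e^{t/2}$, the map $\Psi$ is $w\mapsto(w-1)^2/w$. It is a diffeomorphism of $U$ onto its image, preserving the radial orientation in the first case and reversing it in the second. It stretches tangential directions by $\lambda$ and the radial direction by $\lambda g/b$. Since $\lambda^N=b^2$, its Jacobian is $\lambda j$.

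On $\partial^*E\cap U$ write $\nu_E=z\theta+\nu'$ with $\nu'\perp\theta$. At the image point, the outer vector area element of $\Psi(A)$ is $(b^2z\theta\pm bg\nu')\,d\mathcal H$. In the second case, the sign in $\nu_A=-\nu_E$ and the radial reversal cancel in the radial component. With $k=b^2/g^2\le1$, the new tilt density is therefore

$$g^2\Big(\sqrt{k^2z^2+k(1-z^2)}-kz\Big)\le g^2(1-z).$$

This inequality follows from the identity

$$(1-z+kz)^2-k^2z^2-k(1-z^2)=(1-k)(1-z)^2 .$$

In the second case, the part of $\partial^*A$ on $\partial B_\rho$ is mapped to a spherical piece with normal $\theta$, which has no tilt.

To handle $\partial B_R$, apply this computation to $A\cap\{|t|>s\}$ and let $s\downarrow0$. The image of the additional boundary has area tending to zero. By lower semicontinuity of the perimeter and (2.1),

$$T_{\Psi(A)}(\mathbb R^n)\le\int_Ug^2\,dT_E .$$

Finally, use (2.1) and the identity $(\kappa\circ\Psi+1)\lambda=\kappa+1-n(1-\lambda)$. ∎

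## 3. A local estimate, uniform in the dimension

**Proposition 4.** There is a universal $C$ with the following property. For every $\Lambda\ge1$ there is $\varepsilon_\Lambda>0$, independent of $n$, such that $v(E)=1$ and $\alpha(E)<\varepsilon_\Lambda$ imply

$$\mathcal A(E)\le C\mathcal F(E),\qquad1-\mu(E)\le\Big(\frac5n+\frac1\Lambda\Big)\mathcal F(E).$$

*Proof.* Let $E$ be bounded and smooth, and not a ball. Let $\eta\in(0,1/10)$ be a small universal constant, fixed in Step 5, and put $\Sigma=\{|\tau|<\eta\}$. In this proof $C$ is universal and independent of $\eta$. The symbol $o(1)$ denotes a quantity that tends to zero as $\alpha(E)\to0$, for fixed $\eta$, **uniformly in $n$ and $E$**.

**Step 1: centering.** Let $\bar\tau$ be $\tau$ truncated to $[-\eta,\eta]$, and set

$$M(y)=\int_E\bar\tau(x-y)\,dv-\int_B\bar\tau\,dv=\int_{(E-y)\Delta B}|\bar\tau|\,dv .$$

The function $\bar\tau-\eta$ is nonpositive, Lipschitz and compactly supported. Hence $M$ is $C^1$ and attains its minimum. Translate $E$ so that the minimum is at $0$. Then

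$$\int_{E\cap\Sigma}\theta\,\frac{dv}r=0,\qquad M(0)\le\eta\,\alpha(E).\tag{3.1}$$

For $0<s\le\eta$ we have $v(E\Delta B)\le Cs+M(0)/s$. Thus

$$\epsilon:=v(E\Delta B)\le C\sqrt{\alpha(E)}=o(1).$$

Let $T_-,T_0,T_+$ be the $T_E$-measures of $\{\tau\le-\eta\}$, $\Sigma$ and $\{\tau\ge\eta\}$. Let $Q_-,Q_0,Q_+$ be the integrals of $|\kappa|1_{E\Delta B}\,dv$ over the same regions, and put $v_+=v(E\cap\{\tau\ge\eta\})$. By (2.3),

$$\mathcal F(E)=T_-+T_0+T_+-Q_--Q_0-Q_+.$$

**Step 2: the shell.** We claim that

$$Q_0\le(\tfrac12+C\eta)T_0+o(1)(Q_0+Q_-+v_+).\tag{3.2}$$

In the variable $s=r^N$ we have $dv/r=\frac nN\,ds\,d\sigma$. Define

$$u(\theta)=\int_{e^{-\eta}}^{e^\eta}(1_E-1_B)(s^{1/N}\theta)\,ds,\qquad\bar u=\int u\,d\sigma,\qquad V=\int(u-\bar u)^2d\sigma.$$

Then $|u|\le2\eta$, and by (3.1) $u$ is orthogonal to the linear functions. Moreover,

$$\frac nN\bar u=\int_\Sigma(1_E-1_B)(1-\kappa/N)\,dv.$$

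This gives $|\bar u|\le2\epsilon$. Since $v(E)=1$, it also gives $|\bar u|\le v_++Q_-/\eta+Q_0$. Hence

$$\bar u^2\le o(1)(Q_0+Q_-+v_+).\tag{3.3}$$

Almost every ray from the origin crosses $\partial E\cap\Sigma$ transversally and finitely often, with alternating signs of $\nu\cdot\theta$. The area formula reads

$$\int_{\partial E\cap\Sigma}f\,\nu\cdot\theta\,d\mathcal H=n\int_{\mathbb S}\ \sum_{\text{crossings}}\operatorname{sgn}(\nu\cdot\theta)\,f\,r^N\,d\sigma.\tag{3.4}$$

Call a ray *bad* if it enters $E$ inside $\Sigma$. Since $(\nu\cdot\theta)_-\le\frac12(1-\nu\cdot\theta)$, formula (3.4) gives $\sigma(\text{bad})\le T_0$.

On almost every other ray, $E\cap\Sigma$ is the segment $e^{-\eta}<s<1+u$, so $\int|s-1||1_E-1_B|\,ds=u^2/2$ over the shell. On a bad ray this integral is at most $C\eta^2$. On $\Sigma$ we have

$$|\kappa|\,dv=n|r-1|\,ds\,d\sigma\le e^\eta\frac nN|s-1|\,ds\,d\sigma.$$

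Therefore

$$Q_0\le\frac{e^\eta}2\,\frac nN\,(V+\bar u^2)+C\eta^2T_0.\tag{3.5}$$

It remains to bound $V$. Let $\xi$ be a smooth tangent field on $\mathbb S$, extended $0$-homogeneously. On $\partial E$,

$$\xi\cdot\nu=\xi\cdot(\nu-\theta)\le(1-\nu\cdot\theta)+\tfrac12|\xi|^2=(1+\tfrac12|\xi|^2)(1-\nu\cdot\theta)+\tfrac12|\xi|^2\,\nu\cdot\theta.$$

Apply the divergence theorem on $E\cap\Sigma$, noting that $\xi$ has no flux through spheres. On each ray, the alternating sum of the increasing numbers $r^N$ in (3.4) is at most $e^\eta$. We obtain

$$\frac nN\int u\operatorname{div}_{\mathbb S}\xi\,d\sigma\le\big(1+\tfrac12\|\xi\|_\infty^2\big)T_0+\frac{ne^\eta}2\int|\xi|^2d\sigma.\tag{3.6}$$

We also need the following dimension-free estimate on $\mathbb S$:

$$\|\nabla\phi\|_\infty\le\tfrac\pi2\|\Delta_{\mathbb S}\phi\|_\infty.\tag{3.7}$$

To prove it, fix a unit vector $e$ and let $d$ be the geodesic distance to $e$. On the hemisphere $d<\pi/2$ we have $\Delta_{\mathbb S}(d^2/2)=1+(n-2)d\cot d\ge1$. By the maximum principle, the odd part of $\phi$ under reflection in $e^\perp$ is bounded there in absolute value by $\frac12\|\Delta_{\mathbb S}\phi\|_\infty(\pi^2/4-d^2)$. Differentiating at the equator bounds $\partial_e\phi$ on $e^\perp\cap\mathbb S$. Since $e$ is arbitrary, (3.7) follows.

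Now solve $\Delta_{\mathbb S}\phi=u-\bar u$ and take $\xi=2\nabla\phi$. To justify this choice, first smooth $u$ by the heat semigroup and then pass to the limit. By (3.7), $\|\xi\|_\infty\le C\eta$. Only spherical harmonics of degree at least $2$ occur in $u-\bar u$, so $\int|\nabla\phi|^2d\sigma\le V/(2n)$. Thus (3.6) gives

$$\frac{2n}NV\le(1+C\eta^2)T_0+e^\eta V,$$

and hence $\frac nNV\le(1+C\eta)T_0$. Together with (3.3) and (3.5), this proves (3.2).

**Step 3: the exterior.** Put $\ell=\log(1/\epsilon)$, which tends to infinity. Apply Lemma 3 with $R=1$ and with either $U=\{\tau>0\}$ or $U=\{-\eta<\tau<0\}$. In both cases $v(\Psi(A))\le v(A)\le\epsilon$, so (2.2) gives $\mathcal F(\Psi(A))\ge\ell\,v(\Psi(A))$. By (2.4),

$$\int_Ug^2\,dT_E\ge\int_A\Phi\,dv,\qquad\Phi=gb\big(\kappa+1+\ell b^2-4\log(1/b)\big).$$

We have three lower bounds for $\Phi$, in which $c_\eta>0$ depends only on $\eta$.

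- On $\Sigma$, $\Phi\ge-o(1)|\kappa|$. Indeed, there $\kappa+1\ge0$ and $g\le C|\kappa|$, while $\inf_{0<b\le1}b(\ell b^2-4\log(1/b))\to0$ as $\ell\to\infty$.
- On $\{\tau\ge\eta\}$, $\Phi\ge\kappa+c_\eta\ell-7$. Here we use $(1-j)\kappa\le3\tau e^{-\tau/2}\le3$.
- On $\{-\eta<\tau<-\eta/2\}$, $\Phi\ge c_\eta\ell-4$.

For $\alpha(E)$ small enough in terms of $\eta$ and $\Lambda$, the two choices of $U$ therefore give

$$Q_++(\Lambda+1)v_+\le T_++\eta^2T_0+o(1)Q_0,\tag{3.8}$$

$$v\big(\{-\eta<\tau<-\eta/2\}\setminus E\big)\le o(1)(T_0+Q_0).\tag{3.9}$$

**Step 4: the interior.** On $\Sigma$, the measure $dv$ is comparable to $d\tau\,d\sigma$. By (3.9), there is a radius $\rho$ with $-\eta<N\log\rho<-\eta/2$, and with $\partial B_\rho$ transversal to $\partial E$, such that

$$m:=\sigma\{\theta:\rho\theta\notin E\}\le o(1)(T_0+Q_0).$$

Let $f=1-Nr/n$. In $B$ we have $0\le f\le1$ and $\operatorname{div}(f\theta)=|\kappa|$. On $\Sigma$ we have $f\le\frac12+\eta$.

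Apply the divergence theorem to $f\theta$ on $B_\rho\setminus E$. On $\partial E$, the flux density is $-f\,\nu\cdot\theta\le\frac f2(1-\nu\cdot\theta)$. The flux through $\partial B_\rho\setminus E$ is $(n-N\rho)\rho^Nm\le m$. Hence

$$Q_-\le\tfrac12T_-+(\tfrac14+\eta)T_0+o(1)(T_0+Q_0).\tag{3.10}$$

**Step 5: conclusion.** Add (3.8) to $\frac54$ times the sum of (3.2) and (3.10). The resulting coefficient of $T_0$ is $\frac{15}{16}+C\eta+o(1)$. Fix $\eta$ small, and then $\varepsilon_\Lambda$ small. Absorbing the errors, we get

$$\mathcal F(E)\ge\tfrac15(Q_0+Q_-)+\Lambda v_+.$$

On $\{\tau<\eta\}$ we have $n|r-1|\le C|\kappa|$, so $\mathcal A(E)\le C(Q_0+Q_-)+v_+$. Since $\kappa\le N$, (2.3) gives $1-\mu(E)\le\frac1n(Q_0+Q_-)+v_+$. Both assertions follow. ∎

## 4. Proof of Theorem 2(a)

For a half-space $H$, let $\tilde E$ be the reflection of $E$ in $\partial H$. The polarization of $E$ is

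$$E^H=\big((E\cup\tilde E)\cap H\big)\cup(E\cap\tilde E).$$

Polarization preserves volume and does not increase perimeter. If $v(E)=1$, a suitable sequence of iterated polarizations of $E$ converges to $B$ in $L^1$ [BS, VS].

Let $E$ be bounded with $v(E)=1$. We must show that

$$\mathcal A(E)+1-\mu(E)\le C\mathcal F(E).\tag{4.1}$$

If $\alpha(E)<\varepsilon_1$, this follows from Proposition 4. Suppose that $\alpha(E)\ge\varepsilon_1$.

The set $E^H$ varies continuously in $L^1$ as $H$ is translated, and it equals $E$ once $H\supset E$. So each step in the sequence of polarizations can be realized by a continuous path of sets of volume $|B|$ and perimeter at most $P(E)$. One set $F$ on these paths has $\alpha(F)=\varepsilon_1/2$. By Proposition 4 and (1.1),

$$\mathcal F(E)\ge\mathcal F(F)\ge\frac{\varepsilon_1^2}{48C}.$$

The left side of (4.1) is at most $3$, so (4.1) follows. ∎

## 5. Bounded deficit forces concentration

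Call a set *admissible* if it is bounded, open and of finite perimeter. Put $R_n=1+n^{-1/7}$.

**Proposition 5.** For every $K\ge1$ there is $c_K>0$ such that the following holds for all sufficiently large $n$, depending on $K$. If $E\subset\mathbb R^n$ is admissible, $0<v(E)\le1$ and $\mathcal F(E)\le Kv(E)$, then

$$\max_yv(E\cap B_{R_n}(y))\ge c_K.$$

We first prove a Gaussian statement. For a random vector $W$ with density $f$, let $\mathsf S(W)=-\int f\log f$ be its entropy and $J(W)=\mathbb E|\nabla\log f(W)|^2$ its Fisher information. Let $G$ be an independent standard Gaussian vector, and let $W_t=W+\sqrt t\,G$ have density $f_t$.

We use the following classical facts for vectors with finite second moment and entropy (see [DCT]). The function $\mathsf S(W_t)$ is continuous on $[0,\infty)$, with derivative $\frac12J(W_t)$ for $t>0$. If $J(W)<\infty$, then

$$\nabla\log f_t(W_t)=\mathbb E[\nabla\log f(W)\mid W_t]=-t^{-1/2}\,\mathbb E[G\mid W_t].\tag{5.1}$$

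The Shannon–Stam inequality gives

$$\mathsf S(W_t)-\mathsf S(\sqrt{1+t}\,G)\ge\frac{\mathsf S(W)-\mathsf S(G)}{1+t}.\tag{5.2}$$

**Lemma 6.** Let $K\ge1$, and let $W$ have finite second moment and a positive Lipschitz density $f$. Assume $J(W)\le n+1$ and $\mathsf S(W)\le\mathsf S(G)+K$. Then $\mathsf S(W)\ge\mathsf S(G)-\frac12$. If $n$ is large in terms of $K$, then $Y=W+\nabla\log f(W)$ satisfies

$$\mathbb P(|Y-y|\le3n^{1/3})\ge e^{-2K-7}\quad\text{for some }y\in\mathbb R^n.$$

*Proof.* Put

$$\Delta(t)=\mathsf S(W_t)-\mathsf S(\sqrt{1+t}\,G),\qquad\mathcal E(t)=\mathbb E\big|Y-\mathbb E[Y\mid W_t]\big|^2.$$

By (5.1), the conditional expectation of $Y-W_t=\nabla\log f(W)-\sqrt t\,G$ given $W_t$ is $(1+t)\nabla\log f_t(W_t)$. Hence

$$\mathcal E(t)=J(W)+tn-(1+t)^2J(W_t)\le1-2(1+t)^2\Delta'(t).$$

So $\Gamma(t)=\Delta(t)+\frac1{2(1+t)}$ satisfies $\Gamma'(t)\le-\mathcal E(t)/(2(1+t)^2)$. Its limit at infinity is nonnegative, because $\mathsf S(W_t)\ge\mathsf S(\sqrt t\,G)$. Therefore

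$$0\le\Gamma(t)\le\Gamma(0)\le K+\tfrac12,\qquad\int_0^\infty\frac{\mathcal E(t)}{(1+t)^2}\,dt\le2K+1.$$

The inequality $\Gamma(0)\ge0$ is the first assertion. For the second, fix $t$ with $\sqrt n\le1+t\le2\sqrt n$ and $\mathcal E(t)\le(4K+2)\sqrt n$.

Let $W_t'=W+\sqrt t\,G'$, where $G'$ is a further independent standard Gaussian. The conditional entropy satisfies

$$\mathsf S(W\mid W_t')-\mathsf S(G)=\Delta(0)-\Delta(t)-\frac n2\log\Big(1+\frac1t\Big)\ge-\frac12-\frac n{2t}.$$

Apply (5.2) conditionally on $W_t'$. For large $n$, the mutual information of $W_t$ and $W_t'$ satisfies

$$I=\mathsf S(W_t)-\mathsf S(W_t\mid W_t')\le\Delta(t)+\frac{1+n/t}{2(1+t)}\le K+2.$$

Let $X=\mathbb E[Y\mid W_t]$ and $X'=\mathbb E[Y\mid W_t']$. By Markov's inequality, each is within $n^{1/3}$ of $Y$, except with probability at most $(4K+2)n^{-1/6}$. So for large $n$ the event $|X-X'|\le2n^{1/3}$ has probability at least $\frac12$.

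Let $q$ be the probability of this event under the product of the laws of $W_t$ and $W_t'$. The data processing inequality for relative entropy gives $I\ge\frac12\log(1/q)-\log2$, so $q\ge\frac14e^{-2K-4}$. By Fubini's theorem, some $y$ satisfies $\mathbb P(|X-y|\le2n^{1/3})\ge q$. Using once more that $X$ is close to $Y$ completes the proof. ∎

*Proof of Proposition 5.* The constants $c_K,C_K$ depend only on $K$, and $n$ is large.

**Step 1: a set of bounded mean curvature.** Let $\Lambda=n+K+1$. Since $P(E)<\Lambda|E|$, there is $\varphi\in C_c^\infty(E)$ with $0\le\varphi\le\Lambda$ and $\int\varphi\,dx>P(E)$.

Minimize $P(F)-\int_F\varphi\,dx$ among sets of finite measure. Intersecting with a ball that contains $E$ does not increase this energy, so a bounded minimizer $F$ exists. Its energy is negative. Thus $|F|>0$ and $p(F)\le\Lambda\le2n$, and the isoperimetric inequality gives $v(F)\le4$.

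By the regularity theory for almost minimizers [M, Part III], we may take $F$ closed, with $\partial F=\overline{\partial^*F}$. The set $\partial^*F$ is a smooth hypersurface whose principal curvatures sum to $\varphi\le\Lambda$.

Every boundary point touched by an exterior ball belongs to $\partial^*F$. Indeed, a tangent cone there is minimizing and lies in a half-space, so it is a half-space. This is the standard observation from the proof of the Lévy–Gromov inequality.

Put $a=\sqrt n/2$ and $F'=(a\Lambda/N)F$. The principal curvatures $k_i$ of $\partial^*F'$ satisfy $\sum k_i\le N/a$. Also

$$P(F')\le C_KP(B_a),\qquad|F'|\le C_K|B_a|.$$

**Step 2: a nearly Gaussian density.** Let $\rho=a+\operatorname{dist}(\cdot,F')$, and let $W$ have the probability density

$$f=Z^{-1}(2\pi)^{-n/2}e^{-\rho^2/2}.$$

Almost every $z\notin F'$ can be written uniquely as $x+s\nu(x)$. Here $x=\operatorname{pr}(z)\in\partial^*F'$ is the nearest point of $F'$, and $s>0$ is less than the cut distance at $x$. Write the Jacobian of this parametrization as

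$$\prod_i(1+sk_i)=\omega(x,s)\,(1+s/a)^N,$$

and set $\omega=0$ from the cut distance on. The function $k\mapsto k/(1+sk)$ is concave and increasing, so $\sum_ik_i/(1+sk_i)\le N/(a+s)$. Hence $\omega(x,\cdot)$ is nonincreasing and at most $1$. For every Borel $\psi\ge0$,

$$Z\,\mathbb E\big[\psi(\operatorname{pr}W,\rho(W));\,W\notin F'\big]=\frac1{P(B_a)}\int_{\partial^*F'}\mathbb E\big[\psi(x,|G|)\,\omega(x,|G|-a);\,|G|>a\big]\,d\mathcal H^{n-1}(x).\tag{5.3}$$

The remaining mass is exponentially small:

$$Z\,\mathbb P(W\in F')\le C_K\mathbb P(|G|\le a)\le C_Ke^{-cn}.\tag{5.4}$$

In particular $Z\le C_K$. Since $\omega(x,\cdot)$ is nonincreasing and $\rho=a$ on $F'$, formula (5.3) also gives

$$J(W)\le\mathbb E\rho(W)^2\le\mathbb E\big[|G|^2\bigm||G|>a\big]\le n+1.$$

Consequently

$$\mathsf S(W)-\mathsf S(G)=\log Z+\tfrac12\big(\mathbb E\rho(W)^2-n\big)\le\log Z+\tfrac12.$$

So Lemma 6 applies, with $K$ replaced by a constant depending only on $K$. Its first assertion gives $Z\ge e^{-1}$.

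**Step 3: return to $E$.** When $W\notin F'$, we have $Y=\operatorname{pr}W-a\,\nu(\operatorname{pr}W)$. By Lemma 6 and (5.4), with probability at least $c_K$ we have $W\notin F'$ and $|\operatorname{pr}W-y|\le a+3n^{1/3}$.

Use (5.3) with $\omega\le1$ and $Z\ge e^{-1}$, and scale back. We find a point $y'$ such that

$$\mathcal H\big(\partial^*F\cap B_{1+6n^{-1/6}}(y')\big)\ge c_Kn.$$

Comparing $F$ with $F\setminus B_R(y')$ gives, for almost every $R$,

$$\mathcal H(\partial^*F\cap B_R(y'))\le\mathcal H(F\cap\partial B_R(y'))+\Lambda\,v(E\cap B_R(y')).$$

Since $v(F)\le4$, we can choose $R\in(1+6n^{-1/6},1+7n^{-1/6})$ for which the first term on the right is at most $4n^{1/6}$. As $R\le R_n$ and $\Lambda\le2n$, the proposition follows. ∎

## 6. Proof of Theorem 2(b)

In this section $o(1)$ refers to $n\to\infty$.

**Lemma 7.** Let $E$ be admissible with $v(E)\le1$, and let $y\in\mathbb R^n$. There are a radius $R$ with $R_n\le R\le1+o(1)$ and an admissible set $E'$ such that, with $m=v(E\cap B_R(y))$:

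(i) $v(E)-m-o(1)\le v(E')\le v(E)-m$;

(ii) $\mathcal F(E')\le\mathcal F(E)-m\log(1/m)+o(1)$;

(iii) $v(E'\cap B_\rho(z))\le v\big((E\setminus B_R(y))\cap B_{\rho+C/n}(z)\big)+o(1)$ for every ball $B_\rho(z)$.

The errors depend only on $n$, and $C$ is universal.

*Proof.* Take $y=0$ and define

$$\operatorname{err}(L)=\int_{E\cap\{\tau>L\}}(1+\tau)e^{-(\tau-L)/2}\,dv.$$

By Fubini's theorem,

$$\int_1^\infty\operatorname{err}(L)\,\frac{dL}L\le\int_0^\infty(2+t)e^{-t/2}\,dt=8.$$

So some $L\in[n^{6/7},n^{7/8}]$ has $\operatorname{err}(L)\le C/\log n$. Put $R=e^{L/N}$, so that $t=\tau-L$, and let $E'=\Psi(E\setminus\overline B_R)$.

By (2.5), $0\le1-\lambda j\le7e^{-t/2}$ for $t>0$. This gives (i).

The total tilt of $E\cap B_R$ is $T_E(B_R)$, because its boundary on $\partial B_R$ has normal $\theta$. So (2.1), Lemma 3 and (2.5) give

$$\mathcal F(E\cap B_R)+\mathcal F(E')-\mathcal F(E)\le\int_{E\setminus B_R}\big[(1-j)(\kappa+1)+nj(1-\lambda)\big]dv\le11\operatorname{err}(L).$$

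With (2.2), this gives (ii).

For $n\ge3$, the map $\Psi$ moves a point with $t\ge1$ by $r(1-\lambda)\le Cn^{-1}e^{t/N-t/2}\le C/n$. The set $E\cap\{0<t<1\}$ has $v$-measure at most $2\operatorname{err}(L)$. Since the Jacobian of $\Psi$ is at most $1$, (iii) follows. ∎

Put

$$k_n=n\,\frac{2^{1/n}-1}{1-2^{1/n-1}},$$

so that $k_n\to2\log2$. By (2.3), the inequality in Theorem 2(b) says that $\mathcal F(E)\ge k_n(1-\mu(E))$ when $v(E)=1$.

Suppose it fails in infinitely many dimensions. Then there are bounded smooth open sets $E=E_n$ with

$$v(E)=1,\qquad\mathcal F(E)<k_n(1-\mu(E)).\tag{6.1}$$

We pass to subsequences without further comment. Thus $\mathcal F(E)\to D$ and $\mu(E)\to\bar\mu$, where

$$D\le(2\log2)(1-\bar\mu).\tag{6.2}$$

**Step 1: $D>0$.** Theorem 2(a) and Proposition 4 show that, for any sequence of sets with $v=1$ in dimensions tending to infinity,

$$\mathcal F\to0\quad\Longrightarrow\quad1-\mu\le o(1)\,\mathcal F.\tag{6.3}$$

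So (6.1) forces $D>0$, and hence $\bar\mu<1$.

**Step 2: $E$ consists of two equal clusters.** Start with $E^0=E$. Suppose that $E^k$ has been constructed, with $\mathcal F(E^k)\le D+o(1)$. If $v(E^k)\to0$, stop. Otherwise choose $y_{k+1}$ maximizing $v(E^k\cap B_{R_n}(y))$, and apply Lemma 7 there to obtain $E^{k+1}$. Let $m_{k+1}$ be the limit of the corresponding masses $m$.

If $\lim_nv(E^k)\ge s>0$, Proposition 5 gives $m_{k+1}\ge c_{(D+1)/s}$. By (i), it follows that the finite or infinite sequence $(m_i)$ has sum $1$. By (ii) and $\mathcal F(E^k)\ge0$,

$$\sum_im_i\log(1/m_i)\le D.$$

For each fixed $i$, iterating (iii) shows that $E$ has mass at least $m_i-o(1)$ in a ball of radius $1+o(1)$. Hence $m_i\le\bar\mu$. Put $m_*=\max_im_i<1$. By (6.2),

$$\sum_im_i\log(1/m_i)\le(2\log2)(1-m_*).\tag{6.4}$$

If $\frac12<m_*<1$, the left side is at least $m_*\log\frac1{m_*}+(1-m_*)\log\frac1{1-m_*}$. By strict concavity this exceeds the right side, which is impossible.

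If $m_*\le\frac12$, the left side is at least $\log(1/m_*)\ge(2\log2)(1-m_*)$. Equality throughout requires every $m_i$ to equal $\frac12$.

So the sequence $(m_i)$ is $(\frac12,\frac12)$, and (6.2) gives $D=\log2$ and $\bar\mu=\frac12$. By (iii), $E$ contains disjoint sets $X_1,X_2$ with

$$X_i\subset B_{1+o(1)}(y_i),\qquad v(X_i)\to\tfrac12.$$

Let $d=|y_1-y_2|$. Evaluating the potential at $y_1$ gives $\mu(E)\ge\frac12+\frac1{2(d+2)}-o(1)$. Therefore $d\to\infty$.

**Step 3: the interaction exceeds the cost of a cut.** Consider the slab orthogonal to the segment $[y_1,y_2]$ over its middle third. It contains mass $o(1)$ of $E$. So some hyperplane $\Pi$ in the slab, transversal to $\partial E$, has $\mathcal H(E\cap\Pi)=o(1/d)$.

This hyperplane cuts $E$ into pieces $F_i\supset X_i$ with $v_i=v(F_i)\to\frac12$. Label them so that $v_1\ge\frac12$, and put $D_i=n\delta(F_i)\ge0$. Then

$$\mathcal F(E)=n\big(v_1^{N/n}+v_2^{N/n}-1\big)+v_1^{N/n}D_1+v_2^{N/n}D_2-o(1/d).\tag{6.5}$$

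The first term on the right tends to $\log2=D$, so $D_1\to0$. By (6.3) and scaling,

$$\mu(F_1)\ge v_1^{N/n}\big(1-o(1)D_1\big).$$

Let $z$ attain the maximum in $\mu(F_1)$. The set $F_1\setminus X_1$ has mass $o(1)$, so it contributes $o(1)$ to this maximum. If $|z-y_1|>4$, then $X_1$ contributes at most $\frac14+o(1)$, contradicting $\mu(F_1)\to\frac12$. Hence $|z-y_1|\le4$ for large $n$. Adding the contribution of $X_2$ at $z$ gives

$$\mu(E)\ge v_1^{N/n}\big(1-o(1)D_1\big)+\frac1{3d}.\tag{6.6}$$

The function

$$\Theta(s)=n\big(s^{N/n}+(1-s)^{N/n}-1\big)-k_n\big(1-s^{N/n}\big)$$

is concave and vanishes at $s=\frac12$ and at $s=1$. Thus $\Theta(v_1)\ge0$. By (6.5) and (6.6), for large $n$,

$$\mathcal F(E)-k_n(1-\mu(E))\ge\Theta(v_1)+(1-o(1))v_1^{N/n}D_1+\frac{k_n-o(1)}{3d}>0.$$

This contradicts (6.1) and proves the inequality. The form with $\beta$ follows from $\beta^2=\delta+N\zeta$. Optimality is shown in the next section. ∎

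## 7. Proof of Theorem 1, and sharpness

Scale so that $v(\Omega)=1$. Then $h(B_\Omega)=n$. Let $E\subset\Omega$ have finite perimeter and $v(E)=\rho^n>0$. Then

$$\frac{P(E)}{n|E|}=\frac{1+\delta(E)}\rho\ge1+\delta(E)+(1-\rho).\tag{7.1}$$

Since $\mu(\Omega)\ge\mu(E)$, we have

$$1-N\zeta(\Omega)\ge\rho^N\big(1-N\zeta(E)\big),\qquad\text{and so}\qquad\zeta(\Omega)\le\zeta(E)+1-\rho.\tag{7.2}$$

Let $\psi(r)=1-\max\{-1,\min\{1,n(r-1)\}\}$. This function is nonincreasing with values in $[0,2]$, and

$$\mathcal A(\Omega)=\int_B\psi(|x|)\,dv-\max_y\int_\Omega\psi(|x-y|)\,dv.$$

From $\int_\Omega\psi(|x-y|)\,dv\ge\int_E\psi(|x-y|/\rho)\,dv$ we get

$$\mathcal A(\Omega)\le\rho^n\mathcal A(E)+2(1-\rho^n)\le\mathcal A(E)+2n(1-\rho).\tag{7.3}$$

Part (a) follows from (7.1)–(7.3) and Theorem 2(a), after decreasing $c$ and taking the infimum over $E$.

Since $c_n^*\to2\log2>1$, we may enlarge $n_0$ so that $\delta\ge\zeta$ for $n\ge n_0$. The inequality in (b) then follows from (7.1) and (7.2).

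For (c), let $\zeta_*=(1-2^{1/n-1})/N$ and $\phi(z)=(1-Nz)^{-1/N}$. The function $\phi$ is convex and increasing, and it agrees with $1+c_n^*z$ at $z=0$ and $z=\zeta_*$. There are two cases.

- If $\zeta(E)\le\zeta_*$, Theorem 2(b) gives $1+\delta(E)\ge\phi(\zeta(E))$. By (7.2), $(1+\delta(E))/\rho\ge\phi(\zeta(\Omega))$.
- If $\zeta(E)>\zeta_*$, Theorem 2(b) gives $1+\delta(E)\ge\phi(\zeta_*)\ge\phi(\zeta(\Omega))$.

Taking the infimum over $E$ proves the inequality in (c).

**Sharpness.** Let $\Omega$ be the union of two balls of volumes $m|B|$ and $(1-m)|B|$, where $\frac12\le m<1$, and let their distance tend to infinity. Then

$$\frac{h(\Omega)}{h(B_\Omega)}=m^{-1/n},\qquad\delta(\Omega)=m^{N/n}+(1-m)^{N/n}-1,\qquad N\zeta(\Omega)\to1-m^{N/n}.$$

In the limit there is equality in Theorem 1(c) for every such $m$. Letting $m\to1$ shows that the constant in (1.2) cannot exceed $1$ in any dimension.

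For $m=\frac12$ we get $\delta/\zeta\to c_n^*$, so the constant in Theorem 2(b) is optimal. In this case $\alpha(\Omega)=1$, while both deficits equal $2^{1/n}-1\le1/n$. So the orders in $n$ in both parts (a) are optimal too. ∎
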